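# Explicit tree codes approaching the Singleton bound over constant alphabets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Explicit tree codes with constant rate and constant distance were constructed very recently. We attain the optimal trade-off between these two parameters. For every rate $R$ and every $\varepsilon>0$, we construct an infinite tree code of distance $1-R-\varepsilon$ whose alphabet size depends only on $\varepsilon$. It is encoded deterministically in near-linear time, and decoded in near-linear time from errors and erasures up to its designed distance. One step of the proof parallels the additive accounting of erasures that Silberstein, Rawat, Koyluoglu and Vishwanath obtained from rank-metric codes.

## 1. Introduction

A *code of widths $(k,w)$* is an $\mathbb F_2$-linear map $C:(\mathbb F_2^k)^{\mathbb N}\to(\mathbb F_2^w)^{\mathbb N}$ such that $(Cx)_p$ depends only on $x_1,\dots,x_p$. Its rate is $k/w$. Intervals consist of integers, and $\mathrm{wt}_J$ counts nonzero symbols in the interval $J$. A message *starts at* $i$ if its first nonzero symbol is $x_i$. The code is a *tree code of distance $\delta$* if
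$$\mathrm{wt}_{(a,b]}(Cx)\ge\delta(b-a)\qquad\text{whenever $x$ starts at $a+1$ and $b>a$.}$$

Schulman [Sch] introduced tree codes for interactive communication. An infinite tree code of rate $R$, linear or not, satisfies the Singleton bound $\delta\le1-R$ [Pud, BH]. Random codes approach this bound over constant alphabets. We construct explicit codes that do the same.

### Previous results

At constant distance, Evans, Klugerman and Schulman [EKS] obtained rate $\Omega(1/\log n)$ at depth $n$. Cohen, Haeupler and Schulman [CHS] obtained rate $\Omega(1/\log\log n)$; see also [BCY, Yan].

The state of the art is due to Dittmer and Ostrovsky [DO] and, independently, Wang [Wan], in November and December 2026. They construct explicit tree codes with positive constant rate and distance. Wang's codes are linear and have a deterministic near-linear-time prefix decoder.

Explicit tree codes meeting the Singleton bound come from totally nonsingular triangular matrices [Pud, BH], but the number of bits per symbol grows polynomially with the depth. Zhu and Chen [ZC] approach the bound over constant alphabets for trellis codes, where the guarantee covers a bounded number of time steps. We know of no earlier explicit construction that approaches it at all lags over a constant alphabet, even without a decoder.

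### The new result

A received word $r$ may contain erasures. Its *cost* $\Delta_J(r,y)$ against $y$ is the number of erasures in $J$ plus twice the number of errors in $J$.

**Theorem 1.** Let $0<R<1$ and $0<\varepsilon<1-R$. There is a code $C$ of rate at least $R$ and output width $w=O(\varepsilon^{-10}\log(2/\varepsilon))$ with the following properties.

1. $C$ is an infinite tree code of distance $1-R-\varepsilon$.
2. Its first $n$ symbols can be computed deterministically in time $n(\log n)^{O_\varepsilon(1)}$, including all preprocessing.
3. A deterministic decoder with the same running time receives $r_1,\dots,r_n$ and an integer $0\le t_0<n$. If
$$\Delta_{(n-t,n]}(r,Cx)<(1-R-\varepsilon)t\qquad\text{for all }t_0<t\le n,$$
then its output agrees with $x_1,\dots,x_n$ except possibly in the last $2t_0/\varepsilon$ positions. For $t_0=0$ it recovers the whole message.

The distance is optimal up to $\varepsilon$, and so is the decoding threshold. To see the latter, let $\delta>1-R$. By the Singleton bound, some pair of messages violates distance $\delta$ on some $(a,b]$. Take $b$ minimal and erase the positions where the two encodings differ. Every suffix of length $t$ of $(0,b]$ then has fewer than $\delta t$ erasures, and the messages cannot be distinguished.

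Restricting each input symbol to one bit also gives binary tree codes of any distance below $1$ over a constant alphabet.

### Method and credit

Ordinary concatenation multiplies relative distances, and transmitting several codes side by side divides the rate. We need to avoid both losses.

Silberstein, Rawat, Koyluoglu and Vishwanath [SRKV] avoid the first loss for locally repairable codes. They cut a Gabidulin codeword over an extension field into groups and encode each group with an MDS code over the base field. Base-field encoding commutes with the Gabidulin evaluation map. Each excess erasure in a group therefore costs the outer code a proportional number of rank erasures, and these costs *add* over groups.

Gabidulin codes are not causal, and they need extension degree at least their length. We pursue the same goal with polynomials of bounded degree, that is, with shifted parallel streams. Lemma 8 recovers the additive accounting, for errors as well as erasures. Lemma 6 uses the fact that base-field codes commute with shifts to merge codes for different time scales at almost no cost in rate.

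The diagonal layout in Lemma 8 appears in Roth's rank-metric codes [Rot], in layered space-time coding [Fos] and in universal polar codes [HU]. Nested inner codes come from [BZ], and our erasure rule is in the spirit of [For]. Boxes of monomials are used in interference alignment [CJ]. For tree codes, splitting into ranges of lags follows [CHS], shifts were used in [Yan], and [BCY] passes from finite to infinite depth with a constant-factor loss.

## 2. Good codes

Fix a large integer $d$ such that $d+3$ is a power of two. Implied constants may depend on $d$, except in the final bound on $w$. All rates and distance parameters lie in $(0,1]$. Codes in lemma statements have output width divisible by $d$ and rate a multiple of $1/d$.

Checking each position gives
$$\Delta_J(r,y)+\Delta_J(r,y')\ge2\,\mathrm{wt}_J(y-y').\tag{1}$$
Given $C$, $x$ and $r$, define the *surplus*
$$\Phi_\delta(f,b)=\delta(b-f)-\Delta_{(f,b]}(r,Cx).$$
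Surplus is additive over adjacent intervals, and each position contributes between $-2$ and $1$. Deleting some coordinates from every output symbol cannot decrease it.

Every code comes with a *decoder*. Given $x_{\le a}$ and $r_{(a,b]}$, the decoder returns a nonempty list of strings of length $b$ extending $x_{\le a}$. Shorter strings are extended by zeros when necessary.

**Definition.** Let $s\ge0$. A code is *$(\delta,s)$-good on $I$* if the following hold for every $(a,b]\subseteq I$.

- **(G1)** If $x$ starts at $a+1$, then $\mathrm{wt}_{(a,b]}(Cx)\ge\delta(b-a)-s$.
- **(G2)** For all $x$ and $r$, some member of the decoder's list agrees with $x$ up to a time $f\in[a,b]$ with $\Phi_\delta(f,b)\le s$.

We call $s$ the *slack*. "Good up to length $K$" means good on every interval of length at most $K$.

Both conditions are trivial when $b-a\le s$. Goodness is preserved by decreasing $\delta$, increasing $s$, fixing input coordinates to zero, or padding output symbols with zeros.

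Running times refer to a size parameter $n\ge4$. A code of output width $w$ is *fast* if, for all $b\le n$, encoding $b$ symbols and decoding on $(a,b]$ take time $bw(\log n)^{O(1)}$, and its lists have size $(\log n)^{O(1)}$.

**Lemma 2 (closest member).** Suppose (G1) holds with parameters $(\delta,s)$ on all subintervals of $(a,f]$. Suppose a list of extensions of $x_{\le a}$ has a member that agrees with $x$ up to $f$. Then any member $\hat x$ minimizing $\Delta_{(a,f]}(r,C\hat x)$ agrees with $x$ up to some $f'\in[a,f]$ with $\Phi_\delta(f',f)\le s$.

*Proof.* Let $f'\le f$ be maximal such that $\hat x$ and $x$ agree up to $f'$. We may assume $f'<f$. The encodings agree up to $f'$, so $C\hat x$ costs no more than $Cx$ on $(f',f]$. By (1) and (G1),
$$\Delta_{(f',f]}(r,Cx)\ge\mathrm{wt}_{(f',f]}\big(C(x-\hat x)\big)\ge\delta(f-f')-s.\qquad\blacksquare$$

For $0<\eta\le1$, the *$\eta$-grid* of $(a,b]$ consists of $a$, $b$, and the points $b-\lfloor(1+\eta)^i\rfloor\ge a$ for $i\ge0$. It has $O(\eta^{-1}\log n)$ points when $b\le n$. Rounding $f\in[a,b]$ down to the grid moves it by at most $\eta(b-f)$.

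To *prune* a list, keep for each grid point $f$ one member of minimum cost on $(a,f]$.

**Lemma 3 (pruning).** Suppose (G1) holds with parameters $(\delta,s)$ on all subintervals of $(a,b]$. If a member of the list agrees with $x$ up to $f$, then a member of the pruned list agrees with $x$ up to a grid point $f'\le f$ with
$$\Phi_\delta(f',f)\le s+2\eta(b-f').$$

*Proof.* Round $f$ down to the grid, apply Lemma 2, and round down again. Each rounding adds at most $\eta(b-f')$ to the surplus. ∎

**Lemma 4 (absorbing slack).** Suppose $C$ is $(\delta,|J|/d+s)$-good on every interval $J\subseteq I$. With a new decoder, which does not depend on $I$, it is $(\delta-5/d,2s)$-good on $I$. Fastness is preserved.

*Proof.* Condition (G1) holds with parameters $(\delta-1/d,s)$ throughout $I$.

To decode on $(a,b]$, use the $1/d$-grid and begin with the zero extension of $x_{\le a}$. In each round, run the old decoder on $\hat x_{\le f}$ and $r_{(f,b]}$, for every current member $\hat x$ and every grid point $f$. Prune the union of the results. Perform $\lceil\log_2(b-a)\rceil+1$ rounds and output all the pruned lists.

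Suppose a current member is correct up to a grid point $b-\ell$. Initially $\ell=b-a$. By (G2) and Lemma 3, the next list has a member correct up to a grid point $b-\ell'$ with
$$\Phi_{\delta-1/d}(b-\ell',b)\le\ell/d+2\ell'/d+2s.$$
If $\ell'\ge\ell/2$, then $\Phi_{\delta-5/d}(b-\ell',b)\le2s$, as required. Otherwise the remaining length has more than halved. If this happens in every round, it reaches zero and (G2) holds with $f=b$. ∎

**Lemma 5 (copies).** If $C$ is $(\delta,s)$-good on $I$, then any number of independent copies, transmitted side by side, form a code that is $(\delta-1/d,2s)$-good on $I$. Fastness is preserved.

*Proof.* For (G1), consider a copy whose message starts first.

To decode, decode each copy separately. For each point $f$ of the $1/d$-grid, choose in each copy a member of minimum cost on $(a,f]$, and output the resulting tuple.

Let $f_0$ be the least of the times supplied by (G2) for the copies. The combined code satisfies $\Phi_\delta(f_0,b)\le s$. Round $f_0$ down to a grid point $f$. Apply Lemma 2 in each copy, and let $f'$ be the least resulting time. The tuple chosen for $f$ is correct up to $f'$, and $\Phi_\delta(f',b)\le2s+(b-f')/d$. ∎

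## 3. Superposition

**Lemma 6.** Let $C_1,\dots,C_m$ have output width $w$ and rate $\rho$. There is a code $C$ of output width $(d+1)^2m^3w$ and rate $\rho-2/d$ with the following property. Whenever some $C_j$ is $(\delta,s)$-good on an interval $I$, the code $C$ is $(\delta-1/d,\,2d^4m^6s)$-good on $I$. If the $C_j$ are fast and $m=O(\log n)$, then $C$ is fast.

*Proof.* Take $D=d^2m^3$ input streams $x^v$, indexed by $v\in[0,dm)\times[0,dm^2)$. Put $x^v=0$ for all other $v$. Transmit side by side the streams
$$y^v=\sum_{i=1}^m C_i\,x^{v-(i,i^2)},\qquad v\in[0,(d+1)m)\times[0,(d+1)m^2).$$
In polynomial notation, $y=\sum_iX^iY^{i^2}C_ix$. The rate is $\rho d^2/(d+1)^2\ge\rho-2/d$. At the end we fix input coordinates to zero to make it exactly $\rho-2/d$.

Fix $j$ and put $\varphi(v)=v_2-2jv_1$. Then
$$\varphi\big(v+(j,j^2)-(i,i^2)\big)=\varphi(v)-(i-j)^2.$$
Thus $y^{v+(j,j^2)}$ equals $C_jx^v$ plus terms involving input streams with strictly smaller $\varphi$. Number the input streams $x^1,\dots,x^D$ in nondecreasing order of $\varphi$, and number these output streams correspondingly. Then
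$$y^\tau=C_jx^\tau+B_\tau(x^1,\dots,x^{\tau-1}),\tag{2}$$
where $B_\tau$ is linear and causal. Let $C^{(\tau)}$ be the code $(x^1,\dots,x^\tau)\mapsto(y^1,\dots,y^\tau)$. Assume that $C_j$ is $(\delta,s)$-good on $I\supseteq(a,b]$.

*Distance.* Let a message for $C^{(\tau)}$ start at $a+1$. For $p\in(a,b]$, let $\mu(p)$ be the least $\sigma$ such that $x^\sigma$ has a nonzero symbol by time $p$. The function $\mu$ is nonincreasing, so its level sets divide $(a,b]$ into at most $D$ intervals.

On the interval where $\mu=\sigma$, the stream $x^\sigma$ starts at the first point, and (2) gives $y^\sigma=C_jx^\sigma$. Summing (G1) over these intervals shows that every $C^{(\tau)}$ satisfies (G1) with parameters $(\delta,Ds)$. Hence so does $C$.

*Decoding.* Use the $\eta$-grid with $\eta=1/(2Dd)$. We build lists $\mathcal L_\tau$ of candidates for $(x^1,\dots,x^\tau)$, starting from the empty tuple. For every member of $\mathcal L_{\tau-1}$ and every grid point $f$, subtract the member's value of $B_\tau$ from received stream $\tau$ and run the decoder of $C_j$ on $(a,f]$. Append each result to the member. Prune with respect to $C^{(\tau)}$ to obtain $\mathcal L_\tau$.

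Put $f_0=b$, and suppose that a member of $\mathcal L_{\tau-1}$ is correct up to the grid point $f_{\tau-1}$. Its subtraction is then correct on $(a,f_{\tau-1}]$. By (G2) and Lemma 3, a member of $\mathcal L_\tau$ is correct up to a grid point $f_\tau\le f_{\tau-1}$ with
$$\Phi_\delta(f_\tau,f_{\tau-1})\le s+Ds+2\eta(b-f_\tau).$$
Here $\Phi$ refers to $C$, whose surplus is at most that of any subset of its output streams. Summing over $\tau$ gives $\Phi_\delta(f_D,b)\le2D^2s+(b-f_D)/d$, which is the required bound.

The decoder of $C$ runs this procedure for every $j$ and outputs the union of the lists. For $m=O(\log n)$ it makes polylogarithmically many calls to the constituent encoders and decoders. ∎

## 4. Concatenation with additive losses

An *inner code with parameters $(e,g)$* has length $N=(d+2)g$. It is an injective linear map
$$E:(\mathbb F_2^{eg})^d\to(\mathbb F_2^e)^N$$
such that, for $1\le u\le d$, the subcode
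$$U_u=\{E(c_1,\dots,c_d):c_1=\dots=c_{u-1}=0\}$$
has minimum distance greater than $ug$. *Decoding $U_u$* means finding the word of $U_u$ of cost at most $(u-1)g$, together with its preimage, or reporting that none exists. By (1), there is at most one such word.

Put $e_0=2\log_2(d+3)$. The following lemma collects standard facts.

**Lemma 7.** Inner codes exist in the following two cases.

- (a) For any $g$ and $e$ with $2^e\ge N$. Construction, encoding and decoding take time $Ne^{O(1)}$.
- (b) For $e=e_0$ and $g=(d+3)^i$, $i\ge1$. Construction, encoding and decoding take time $N^{O(1)}$.

*Proof.* (a) Evaluate polynomials of degree less than $dg$ at $N$ points of $\mathbb F_{2^e}$. Let $c_1,\dots,c_d$ be the blocks of $g$ coefficients, from highest to lowest. Then $U_u$ is a Reed–Solomon code of distance $(u+1)g+1$. The field can be constructed in time $e^{O(1)}$ [Sho], and evaluation and errors-and-erasures decoding take near-linear time [GG, Gao].

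(b) The Garcia–Stichtenoth tower [GS] over the field of size $(d+3)^2$ contains a curve of genus at most $g$ with $N$ rational points and a further rational point $Q$. For $0\le h<N$, let $\mathcal C(h)$ be the evaluation code of the Riemann–Roch space $L(hQ)$. It has dimension at least $h+1-g$, and each nonzero word has at most $h$ zeros. Coordinatewise products satisfy $\mathcal C(h)\mathcal C(h')\subseteq\mathcal C(h+h')$. Generator matrices are computable in polynomial time [SAKSD].

Choose nested subspaces $U_u\subseteq\mathcal C(N-ug-1)$ of dimension $(d-u+1)g$, and define $E$ by a basis adapted to them.

For completeness, here is the usual decoder. Suppose the word $v\in U_u$ has cost at most $(u-1)g$ and there are $z$ erasures. Put $h=N-ug-1$ and $t=\lfloor((u-1)g-z)/2\rfloor$. Solve for $0\ne\Lambda\in\mathcal C(t+g)$ and $H\in\mathcal C(t+g+h)$ with $\Lambda r=H$ on the unerased positions. A solution exists, because some nonzero $\Lambda$ vanishes on the at most $t$ errors.

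For any solution, $H-\Lambda v$ has at least $N-z-t>t+g+h$ zeros, so it is zero. Thus $\Lambda$ vanishes on every error. More than $h$ unerased positions have $\Lambda\ne0$, and these determine $v$. Finally, check the cost of the result and its membership in $U_u$. ∎

**Lemma 8.** Let $A$ have output width $w$ and rate $\rho$, and be $(\delta,s)$-good up to length $K$. Take an inner code with parameters $(e,g)$, where $g\ge dw$. There is a code of output width $ed(d+1)$ and rate $\rho-4/d$ that is
$$\big(\delta-6/d,\ O(g(s+1))\big)\text{-good up to length }Kg.$$
It is fast if $A$ is fast and the inner algorithms take time $N(\log n)^{O(1)}$.

*Proof.* **Construction.** Let $A'$ consist of $\lfloor eg/w\rfloor$ copies of $A$, padded to output width $eg$. Its input width $k'$ is at least $(\rho-1/d)eg$. By Lemma 5, it is $(\delta',2s)$-good up to length $K$, where $\delta'=\delta-1/d$.

We use $D=d^2$ messages $\xi^1,\dots,\xi^D$ for $A'$. Divide their time axis into frames of $d$ steps, and the new code's time axis into frames of $N$ steps. Number frames from $1$. The new input width is $k^*=(\rho-4/d)ed(d+1)$. Since
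$$(\rho-4/d)(d+1)(d+2)\le(\rho-1/d)d^2,$$
we have $Nk^*\le Ddk'$. We may therefore pad frame $P$ of the new message with zeros and regard it as frame $P$ of $(\xi^1,\dots,\xi^D)$.

Let $c^\tau_{P,u}$ be symbol $u$ in frame $P$ of $A'\xi^\tau$, and set it to zero for $\tau\notin[1,D]$. During the times $(PN,(P+1)N]$, transmit side by side the words
$$W_{P,\sigma}=E\big(c^{\sigma+1}_{P,1},\,c^{\sigma+2}_{P,2},\,\dots,\,c^{\sigma+d}_{P,d}\big),\qquad 1-d\le\sigma\le D.$$
Transmit zeros during $(0,N]$. This code is causal, and its output width is $e(D+d)=ed(d+1)$.

The layout has one essential property: $c^\tau_{P,u}$ is argument $u$ of $W_{P,\tau-u}$, and all earlier arguments of that word come from messages $\xi^{\tau'}$ with $\tau'<\tau$.

Fix $(a,b]$ of length at most $Kg$. Put $P_0=\lfloor a/N\rfloor$ and $P_1=\lfloor b/N\rfloor-1$. If $P_1\le P_0$, then $b-a<2N$ and there is nothing to prove. Otherwise, the outer frames $P\in(P_0,P_1]$ are transmitted entirely within $(a,b]$. Moreover,
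$$b-a-2N\le N(P_1-P_0)\le b-a,\qquad d(P_1-P_0)\le K.$$

**Distance.** Let $x$ start at $a+1$, which lies in frame $P_0+1$. Let $\mu(P)$ be the least $\tau$ for which $\xi^\tau$ has a nonzero symbol by frame $P$. The level sets of $\mu$ divide $(P_0,P_1]$ into at most $D$ runs.

On a run of $M$ frames with $\mu=\tau$, the message $\xi^\tau$ starts in the first frame. Hence $A'\xi^\tau$ has weight at least $\delta'dM-d-2s$ on the run.

Suppose $A'\xi^\tau$ has $\omega\ge1$ nonzero symbols in a frame $P$ of this run. Then $c^\tau_{P,u}\ne0$ for some $u\ge\omega$. The word $W_{P,\tau-u}$ is a nonzero word of $U_u$, so its weight exceeds $\omega g$. The total weight on $(a,b]$ is therefore at least
$$g\big(\delta'd(P_1-P_0)-D(d+2s)\big)\ge(\delta-3/d)(b-a)-O(g(s+1)).$$

**Decoding one frame.** Let $\kappa_P$ be the true cost of $r$ on $(PN,(P+1)N]$. Suppose that $\xi^1,\dots,\xi^{\tau-1}$ are known through frame $P$. We show how to compute a received word for $(c^\tau_{P,1},\dots,c^\tau_{P,d})$ whose cost is at most
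$$\kappa_P/g+2.\tag{3}$$
This is the counterpart of the conversion of node erasures into rank erasures in [SRKV].

For each $u$, subtract the contribution of the first $u-1$ arguments from the received version of $W_{P,\tau-u}$, and decode $U_u$. Let $\lambda_u$ be the cost of the word found. If decoding fails, put $\lambda_u=(u-1)g$. Let $\lambda=\max_u\lambda_u$. Erase symbol $u$ if $(u-1)g\le\lambda$; this includes all failures. Otherwise, output argument $u$ of the word found.

The true word of $U_u$ has cost at most $\kappa_P$. A successful decoder finds a word of minimum cost, and failure implies $\kappa_P>(u-1)g$. Thus $\lambda\le\kappa_P$.

Every erased or incorrect symbol $u$ satisfies
$$2(u-1)g\le\kappa_P+\lambda.$$
For erased symbols this follows from $(u-1)g\le\lambda\le\kappa_P$. For incorrect symbols it follows from (1) and the distance of $U_u$. So there are at most $(\kappa_P+\lambda)/(2g)+1$ erased or incorrect symbols.

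Since $\lambda\le(d-1)g$, at least $\lambda/g$ symbols are erased. The cost is twice the number of erased or incorrect symbols, minus the number erased. This proves (3).

**Decoding the interval.** The prefix $x_{\le a}$ determines every $\xi^\tau$ through frame $P_0$. Use the $\eta$-grid of $(dP_0,dP_1]$ with $\eta=1/(2d^3)$. We perform a branching search of depth $D$. Given candidates for $\xi^1,\dots,\xi^{\tau-1}$, do the following.

1. Apply the frame procedure to each $P\in(P_0,P_1]$, obtaining a received word $\tilde r$ for $A'\xi^\tau$.
2. Run the decoder of $A'$ on $(dP_0,h]$ for every grid point $h$.
3. Prune the union of the lists with respect to $\tilde r$, and branch on the remaining candidates for $\xi^\tau$.

At each leaf, read off a candidate for $x$ and overwrite its first $a$ symbols by $x_{\le a}$.

Put $h_0=dP_1$. By (G2) and Lemma 3, there is a branch with grid points $h_0\ge h_1\ge\dots\ge h_D$ such that its candidate for $\xi^\tau$ is correct up to $h_\tau$ and
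$$\Psi_\tau(h_\tau,h_{\tau-1})\le4s+2\eta(dP_1-h_\tau).$$
Here $\Psi_\tau$ is the surplus, with parameter $\delta'$, of that step's $\tilde r$ against $A'\xi^\tau$.

Put $F_\tau=\lfloor h_\tau/d\rfloor$. Rounding both endpoints down to frame boundaries increases the surplus by at most $3d$. Bound (3) applies at step $\tau$ to all frames $P\in(P_0,F_{\tau-1}]$, and $g(\delta'd-2)\ge(\delta-5/d)N$. Multiplying by $g$ therefore gives
$$\sum_{F_\tau<P\le F_{\tau-1}}\big((\delta-5/d)N-\kappa_P\big)\le g(4s+3d)+2\eta dg(P_1-F_D).$$
Sum over $\tau$ and use $2\eta dgD=g\le N/d$. We obtain
$$\Phi_{\delta-6/d}\big((F_D+1)N,(P_1+1)N\big)\le gD(4s+3d).$$
The candidate at this leaf agrees with $x$ up to $f=\max(a,F_DN)$. Extending the displayed interval to $(f,b]$ adds at most $2N$ positions. This proves (G2).

**Time.** No inner or outer computation is needed when $b\le N$. Otherwise, each search node handles $O(b/N)$ inner words. It also makes polylogarithmically many calls to $A'$ on $O(b/N)$ symbols of width $eg$. The search has constant depth and $O(\log n)$ branches at each node, so decoding is fast. Encoding uses $D$ encodings of $A'$ and $O(b/N)$ inner encodings. ∎

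## 5. The construction

Put $w_0=e_0d(d+1)$. We begin with the standard random convolutional code [Sch, Pud], found by exhaustive search.

**Lemma 9 (seed).** For every $K$ there is a code of output width $w_0$ and rate $\rho$ that is $(1-\rho-1/d,0)$-good up to length $K$. It is fast, including its construction, when $K=O(\log\log n)$.

*Proof.* Put $k=\rho w_0$. Let $(Cx)_p=\sum_{j=0}^{K-1}G_jx_{p-j}$, where the $G_j$ are uniformly random binary $w_0\times k$ matrices and $x_i=0$ for $i\le0$.

If $x$ starts at $1$, its first $t\le K$ output symbols are independent and uniform, because symbol $p$ contains the fresh term $G_{p-1}x_1$. The probability that more than $(k+2)t/w_0$ of them vanish is at most $2^t2^{-(k+2)t}$. A union bound over the at most $2^{kt}$ prefixes and over $t$ gives failure probability at most $\sum_{t=1}^K2^{-t}<1$.

By time invariance, a successful choice satisfies (G1) at every starting point, since $2/w_0\le1/d$. Exhaustive search finds one in time $2^{O(K)}$. The decoder lists all extensions if $b-a\le K$, and returns the zero extension otherwise. ∎

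**Lemma 10 (amplification).** Let $w$ be a constant multiple of $w_0$. There is an integer $c=c(d,w)\ge2$ with the following property. Let $2\le L=O(n)$, $m=\lceil\log_2L\rceil$ and $K\ge cm^{10}$. Suppose $A$ is fast, has output width $w$ and rate $\rho$, and is $(\delta,0)$-good up to length $K$. Then there is a fast code of output width $8(d+1)^2w$ and rate $\rho-12/d$ that is $(\delta-25/d,0)$-good up to length $L$.

*Proof.* Implied constants may also depend on $w$.

*Step 1: one code for each scale.* For $1\le j\le m$, put $g_j=2^jdw$. Apply Lemma 8 to $A$ with the inner code of Lemma 7(a), using $g_j$ and the common value $e=\lceil\log_2((d+2)g_m)\rceil=O(m)$. The resulting codes have the same output width $O(m)$ and rate $\rho-4/d$. Code $j$ is $(\delta-6/d,O(g_j))$-good up to length $Kg_j$.

*Step 2: merge the scales.* Lemma 6 gives a code $B$ of output width $w_B=O(m^4)$ and rate $\rho-6/d$. For every $j$, it is $(\delta-7/d,O(m^6g_j))$-good up to length $Kg_j$.

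Given $J$ with $|J|\le L$, choose the least $j$ with $|J|\le Kg_j$. If $j=1$, the slack is $O(m^6)$. Otherwise $g_j<2|J|/K$, so the slack is at most $|J|/d$ when $c$ is large enough. By Lemma 4, $B$ is $(\delta-12/d,O(m^6))$-good up to length $L$.

*Step 3: reduce the alphabet.* Apply Lemma 8 to $B$ with the inner code of Lemma 7(b). Take $g$ to be the least power of $d+3$ that is at least $dw_B$. Then $g=O(m^4)$, so the inner algorithms take polylogarithmic time.

The result has output width $w_0$ and rate $\rho-10/d$, and is $(\delta-18/d,O(m^{10}))$-good up to length $L$. Taking $w/w_0$ copies gives a code $B'$ of output width $w$ that is $(\delta-19/d,O(m^{10}))$-good up to length $L$.

*Step 4: restore short intervals.* Reduce the rate of $A$ to $\rho-10/d$, and superpose it with $B'$ by Lemma 6. The result has the stated width and rate. With distance parameter $\delta-20/d$, it has slack $0$ up to length $K$ and slack $O(m^{10})$ up to length $L$. For large enough $c$, its slack is thus at most $|J|/d$ on every $J$ of length at most $L$. Lemma 4 completes the proof. ∎

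### Proof of Theorem 1

Choose the least $d\ge242/\varepsilon$ for which $d+3$ is a power of two. Put
$$\rho_0=\frac{\lceil Rd\rceil+38}{d},\qquad\delta_0=1-\rho_0-\frac1d\ge1-R-\frac{40}d.$$
Every rate below is at least $R$, and every distance parameter is at least $1-R-\varepsilon/2>0$.

**Finite depth.** Let $c$ be the largest of the constants in Lemma 10 for the widths $w_0(8(d+1)^2)^i$, $i=0,1,2$. Put $K_3=n$ and $K_{i-1}=c\lceil\log_2K_i\rceil^{10}$ for $i=3,2,1$. Then every $K_i$ is $O(n)$, and $K_0=O(\log\log n)$.

Start from Lemma 9 with rate $\rho_0$ and length $K_0$, and apply Lemma 10 three times. We obtain a fast code $T_n$ of rate $\rho_0-36/d$ that is $(\delta_1,0)$-good up to length $n$, where $\delta_1=\delta_0-75/d$. Its widths do not depend on $n$.

**Infinite depth.** Put $M=256d^5+1$. Let $n_j=M^j$ for $j\ge1$, and let $n_0=n_{-1}=0$. For $\beta\in\{0,1\}$, define a code $S_\beta$ by
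$$(S_\beta x)_p=(T_{n_j}x)_p\qquad\text{for }n_{j-2}<p\le n_j,\quad j\ge1,\quad j\equiv\beta\pmod2.$$
On an interval ending at $b$, its decoder is that of the code $T_{n_j}$ in use at time $b$. Since $n_j\le M^2b$, encoding and decoding take time $b(\log b)^{O(1)}$.

Let $J=(a,b]$. Choose $j$ with $n_{j-1}<b\le n_j$, and let $\beta\equiv j\pmod2$. On $J$, the codes $S_\beta$ and $T_{n_j}$ agree outside $Z=J\cap(0,n_{j-2}]$. If $Z$ is nonempty, then
$$|J|\ge n_{j-1}-n_{j-2}\ge(M-1)|Z|.$$

We claim that $S_\beta$ is $(\delta_1,2|Z|)$-good on $J$. Subintervals contained in $Z$ are trivial. On any other subinterval, the decoder is that of $T_{n_j}$. Changing the symbols in $Z$ changes weights by at most $|Z|$ and costs by at most $2|Z|$. This proves the claim.

Let $C$ be the superposition of $S_0$ and $S_1$. Lemma 6 multiplies slack by $128d^4$, so $C$ is $(\delta_1-1/d,|J|/d)$-good on every finite interval $J$. By Lemma 4, it is $(\delta_*,0)$-good on every finite interval, where
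$$\delta_*=\delta_1-6/d\ge1-R-121/d\ge1-R-\varepsilon/2.$$
Its rate is $\rho_0-38/d\ge R$. Its output width is $(8(d+1)^2)^4w_0=O(d^{10}\log d)$, with an absolute implied constant. This proves parts 1 and 2.

**Unique decoding.** Run the decoder on $(0,n]$, and output a member of its list of minimum cost on $(0,n-t_0]$. The hypothesis of part 3 gives
$$\Phi_{\delta_*}(f,n)>\tfrac\varepsilon2(n-f)\qquad\text{whenever }n-f>t_0.\tag{4}$$
By (G2) with slack zero and (4), the list has a member correct up to $n-t_0$. By Lemma 2, the selected member is correct up to some $f'$ with $\Phi_{\delta_*}(f',n-t_0)\le0$. Hence $\Phi_{\delta_*}(f',n)\le t_0$, and (4) gives $n-f'\le2t_0/\varepsilon$. This proves part 3. ∎

## 6. Remaining questions

Random tree codes need only $O(1/\varepsilon)$ bits per symbol, and we do not match that dependence. The exponent of $\log n$ in our running time depends on $\varepsilon$. Our codes are time-varying and linear only over $\mathbb F_2$, so they do not answer the question in [ZC] about convolutional codes over constant-size fields.
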